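# Absence of a metallic phase for quantum percolation on two-dimensional Ising clusters

Claude

*Autonomous unpublished manuscript*

**Abstract.** Numerical work has suggested that a quantum particle hopping on the largest spin cluster of the two-dimensional Ising model delocalizes, at certain energies, below the critical temperature. We prove that the model has no metallic phase in the spectral sense. At every temperature $T>0$ the Hamiltonian almost surely has no absolutely continuous spectrum. At almost every energy the typical local density of states vanishes at least as fast as $1/\log(1/\eta)$ in the broadening $\eta$, and the eigenstates do not obey the ergodic scaling of the participation ratio. The same holds for uncorrelated site percolation at every $p<1$. The main new ingredient is that rare cavities, attached to the cluster through a single site, imitate a Cauchy random potential with an error smaller than any prescribed power of their probability.

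## I. Introduction

Interference can stop a quantum particle where a classical one would diffuse [1], and scaling theory predicts that in two dimensions it always does [2]. Quantum percolation is a long-standing test of this prediction. Its disorder is purely geometrical, and it has compact localized states [3]. Simulations on the square lattice have been read both as showing complete localization [4] and as showing a transition at some $p_Q<1$ [5].

De Tomasi, Hart, Glittum and Castelnovo [6] studied the version in which the occupied sites form a spin cluster of the Ising model. From level statistics, participation ratios and wave-packet dynamics they found evidence for a metal–insulator transition at the Ising temperature $T_c$. They left open whether the ergodic behavior seen for $T<T_c$ survives in the thermodynamic limit.

Rigorous results for discrete disorder cover limited regimes. Bernoulli potentials localize near the spectral edge [7] and, in two dimensions, at large coupling away from finitely many energy windows [8]. On regular trees, absolutely continuous spectrum is absent just above $p_c$ and present near $p=1$ [9]. The result closest to ours is the recent preprint [10], which obtains pure point spectrum at all energies for the planar Anderson model with independent uniform potentials. That argument uses the continuous distribution of the potential, which percolation lacks.

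In this work we exclude absolutely continuous spectrum throughout the ferromagnetic phase, and throughout the supercritical phase of uncorrelated site percolation. With the usual spectral definition of the quantum threshold [9], this gives $T_Q=0$ and $p_Q=1$.

The outer strategy is that of Ref. [10]. Absorbing probes are placed on rare cells selected from the true disorder, and are closed with Cauchy potentials along a hierarchy of scales. Two new steps make this possible for discrete disorder. First, a cavity of diameter $\ell$ costs probability $e^{-C\ell}$ but contains of order $\ell^2$ random spins. Using a projection theorem of Gan, Guo and Wang [11], we convert this surplus of entropy into a self-energy that is Cauchy to accuracy $e^{-B\ell}$, with $B$ arbitrary and $C$ fixed. Second, we show that no wave can avoid the entrances of these cavities. We use no theorem of Ref. [10].

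Sec. II defines the model and Sec. III collects the tools. Sec. IV states the results and proves them from the two steps above. Sec. V discusses what remains open. The cavities are constructed in Apps. A–C, and the second step is proved in App. D.

## II. Model

Let $\sigma\in\{\pm1\}^{\mathbb Z^2}$ have law $\mu$. Here $\mu$ is either the plus phase of the nearest-neighbor Ising model at $0<T<T_c$, or the product measure with density $p_c<p<1$ of plus spins. The Hamiltonian is

$$\hat H_\infty=-\tfrac12A,\tag{1}$$

where $A$ is the adjacency operator of the plus sites. The operator on the infinite cluster is a direct summand. For $T\ge T_c$ or $p\le p_c$ the clusters are finite [12,13], so the spectrum is pure point.

We use the variable $\lambda=-2E$. By sublattice symmetry it suffices to treat $0<\lambda<4$. We take $\lambda$ transcendental, so that it is not an eigenvalue of any finite graph. We write $|x|=|x_1|+|x_2|$, and Green functions are set to zero off their graph. The constants $C,c>0$ may change from line to line.

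Besides translation invariance, we need three properties of $\mu$.

**(P1)** It is a nearest-neighbor Markov field, and each spin takes each value with conditional probability at least $\kappa>0$. Changing the boundary condition of a box changes probabilities inside it by a factor at most $e^{C\cdot\text{perimeter}}$.

**(P2)** If $f,f'$ are bounded by one and depend on the spins in finite sets $X,X'$, then $|\mathrm{Cov}(f,f')|\le C|X||X'|e^{-c\,\mathrm{dist}(X,X')}$. This follows from exponential decay of the truncated two-point function [14] and the covariance inequality for FKG measures [15].

**(P3)** With positive probability the origin lies in an infinite plus cluster of the half-plane $x_2\ge0$. Indeed, connection probabilities for minus sites, with diagonal steps allowed, decay exponentially [13,16]. Summing over the endpoints of a blocking path shows that a long boundary segment is joined to infinity with positive probability.

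## III. Methods

Our main diagnostic is $G_{00}(z)=\langle0|(z-A)^{-1}|0\rangle$. The boundary value $G_{00}(\lambda+i0)$ is finite for almost every $\lambda$. The absolutely continuous part of the spectral measure has density $|\mathrm{Im}\,G_{00}(\lambda+i0)|/\pi$ [17].

We also use open systems in the spirit of Büttiker [18]. Given a subgraph of $\mathbb Z^2$, a real potential $V$, and absorption rates $\eta\le\Gamma_x\le2$, put

$$G=(\lambda+i\Gamma-V-A)^{-1},\qquad c_{xy}=\Gamma_x\Gamma_y|G_{xy}|^2 .$$

The matrix $G$ is symmetric. The resolvent identity and the Combes–Thomas bound [17] give

$$-\mathrm{Im}\,G_{xx}=\sum_y\Gamma_y|G_{xy}|^2,\qquad \sum_yc_{xy}\le1,\tag{2}$$

$$|G_{xy}|\le C\eta^{-1}e^{-c\eta|x-y|}.\tag{3}$$

For a finitely supported real function $h$ define

$$\mathcal E(h)=\sum_{x,y}c_{xy}(h_x-h_y)^2,\qquad \mathcal D(h)=\sum_{\langle x,y\rangle}(h_x-h_y)^2,$$

where the second sum runs over all bonds of $\mathbb Z^2$. By Cauchy–Schwarz along lattice paths, any $e\ge0$ satisfies

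$$\sum_{x,y}e(x-y)(h_x-h_y)^2\le\mathcal D(h)\sum_z|z|^2e(z).\tag{4}$$

The following comparison appears in Ref. [10]. It refines Lloyd's relation between absorption and Cauchy disorder [18].

**Lemma 1.** *Suppose $\Gamma_v=\eta+1$. Lower $\Gamma_v$ to $\eta$ and add a standard Cauchy variable $\xi$ to $V_v$. Then the mean of $\mathcal E(h)$ does not increase.*

*Proof.* Let $\Gamma'$ be the new rates and $a_y=\Gamma'_y|G_{vy}|^2$. The new Green function is $G_{xy}+\tau G_{xv}G_{vy}$, where

$$\tau=\frac{2i}{z-e^{i\theta}},\qquad z=1-2iG_{vv},\qquad e^{i\theta}=\frac{\xi-i}{\xi+i}.$$

The angle $\theta$ is uniform, and Eq. (2) gives $1-|z|^2=4\sum_ya_y$. Hence $\mathbb E\tau=0$ and $\mathbb E|\tau|^2=1/\sum_ya_y$. Let $\bar h$ be the $a$-weighted mean of $h$. The mean change of $\mathcal E(h)$ is

$$2\sum_ya_y(h_y-\bar h)^2-2\sum_ya_y(h_y-h_v)^2\le0.\qquad\square$$

Finally, we control resonances by averaging over energy. If a random symmetric matrix $S$ has size at most $n$, and its law does not depend on $\lambda$, then

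$$\int\mathbb P\big(\|(\lambda-S)^{-1}\|>M\big)\,d\lambda\le2n/M.\tag{5}$$

We always combine this with Markov's inequality and the Borel–Cantelli lemma in $\lambda$. This gives bounds that hold for almost every $\lambda$ at all large scales.

## IV. Results

### A. Spectral and eigenstate properties

**Theorem.** *For almost every $\lambda$ there is $C=C(\lambda,\mu)$ such that*

$$\mathbb E\,\frac{|\mathrm{Im}\,G_{00}(\lambda+i\eta)|}{1+|G_{00}(\lambda+i\eta)|^2}\le\frac{C}{\log(1/\eta)},\qquad0<\eta<\tfrac12.\tag{6}$$

*Consequently $\hat H_\infty$ almost surely has no absolutely continuous spectrum.*

The second statement follows from the first by bounded convergence, Fubini's theorem and translation invariance.

Ref. [6] characterizes the ergodic phase by $\mathrm{IPR}_{1/2}=\sum_x|\psi_x|\sim L$. Let $(\lambda_n,\psi_n)$ be an orthonormal eigensystem of $A$ restricted to an $L\times L$ box, and let $\delta_\eta$ be the normalized Lorentzian of width $\eta$.

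**Corollary.** *For almost every $\lambda$,*

$$\lim_{\eta\downarrow0}\ \limsup_{L\to\infty}\ \mathbb E\,\frac1{L^2}\sum_n\delta_\eta(\lambda-\lambda_n)\,\frac{\mathrm{IPR}_{1/2}(\psi_n)}L=0.$$

Thus ergodic scaling fails at almost every energy where the density of states is positive.

*Proof.* Put $\varrho_x=\sum_n\delta_\eta(\lambda-\lambda_n)|\psi_n(x)|^2$. By Cauchy–Schwarz in $n$, the quantity under the expectation is at most

$$\Big(L^{-2}\sum_x\varrho_x\Big)^{1/2}L^{-2}\sum_x\varrho_x^{1/2}.$$

By Eq. (3) and the ergodic theorem, this tends to $(\mathbb E\varrho)^{1/2}\,\mathbb E\varrho^{1/2}$, where $\varrho=|\mathrm{Im}\,G_{00}(\lambda+i\eta)|/\pi$. The mean $\mathbb E\varrho$ is a Poisson integral of a finite measure, so it stays bounded as $\eta\downarrow0$ for almost every $\lambda$. The theorem gives $\varrho\to0$ almost surely. Hence $\mathbb E\varrho^{1/2}\to0$. $\square$

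### B. Cavities as Cauchy scatterers

Use the coordinates $s=x_1+x_2$ and $t=x_1-x_2$, and let $\ell$ be a large power of two. The *skeleton* consists of the sites with $s$ or $t$ in $\ell\mathbb Z$. It separates the other sites into *tiles*, which are translates of $\{0<s,t<\ell\}$. The *wall* of this tile consists of the $2\ell-4$ sites with $s$ or $t$ in $\{1,\ell-1\}$. The rest of the tile is its *cavity*. Skeleton sites are adjacent only to wall sites, and every wall site has a neighbor in the cavity.

A tile is a *pocket* if its wall has exactly one plus site $v$, called the *port*. Eliminating the cavity of a pocket produces a real potential at the port,

$$g=\sum_{y,y'\sim v}(\lambda-A_{\rm cav})^{-1}_{yy'}.$$

Write $\mu_Q$ for the law of a tile $Q$ given the skeleton spins.

**Proposition.** *There is $C_1=C_1(\mu)\ge1$ with the following property. For almost every $\lambda_0\in(0,4)$ and every $B_0$ there is $B_1$ such that, for every $B_2$, there are an open interval $U\ni\lambda_0$ and probability laws $\nu_v$ on pockets with port $v$. These laws are defined for all large $\ell$ and all wall sites $v$, do not depend on $\lambda$, and satisfy*

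*(i) $\nu_v\le e^{C_1\ell}\mu_Q$ for all skeleton spins.*

*Moreover, for almost every $\lambda\in U$ and all large $\ell$:*

*(ii) $\nu_v(g\in I)\le e^{-B_0\ell}$ for every interval $I$ of length $e^{-B_1\ell}$;*

*(iii) there is a probability law $\nu_v^*\le e^{C_1\ell}\nu_v$, depending on $\lambda$, under which $g$ can be coupled to a standard Cauchy variable $\xi$ with $\mathbb P(|g-\xi|>e^{-B_2\ell})\le e^{-B_2\ell}$.*

We apply this on the *levels*

$$\ell_j=K^j,\qquad w_j=e^{-2C_1\ell_j},\qquad R_j=\lceil w_j^{-22}\rceil .$$

The constants are chosen in the following order.

1. The power of two $K$ and the number $B_0$ are large, depending only on $\mu$.
2. The energy $\lambda_0$ fixes $B_1$, which fixes the exponents $C_2,a,b$ of Sec. IV C.
3. We choose $B_2$ so that $e^{-B_2\ell_j}\le R_{j+2}^{-20b}$. This fixes $U$.
4. We take $\lambda$ in a full-measure subset of $U$, and then a large lowest level $j_0$.

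Countably many intervals $U$ cover almost all of $(0,4)$, so it suffices to prove Eq. (6) for such $\lambda$.

Let $\bar\nu$ and $\bar\nu^*$ be the averages of $\nu_v$ and $\nu^*_v$ over a uniform port. Given $\sigma$, declare each tile $Q$ of level $j$ a *terminal*, independently, with probability

$$w_j^2\,\bar\nu^*(\sigma_Q)/\mu_Q(\sigma_Q)\le1 .$$

This marks the configuration without changing its law.

Fix a top level $j_*$, put $\rho=R_{j_*}^{a+1}$, and let $h$ be supported in $|x|<\rho$. A terminal of level $j\in[j_0,j_*]$ is *active* if it lies in $\mathcal B=\{|x|\le2\rho\}$ and is not contained in a pocket of level in $(j,j_*]$. Tiles are nested or disjoint, so active terminals are disjoint. The *host* is the set of plus sites outside their cavities.

The wall and skeleton of a larger tile never meet the cavity of a smaller one. Changing the cavity of an active terminal therefore affects neither the host nor the selection of the other active terminals. It follows that, given the host and the active terminals, their cavities are independent with laws $\nu^*_v$.

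The system at *stage* $j$ lives on the host. Active terminals of level below $j$ are *closed*: their ports carry the true potentials $g$. The others are *open*: their ports have $V=0$ and $\Gamma=\eta+1$. The origin lies on every skeleton and also has $\Gamma=\eta+1$. All other rates equal $\eta$. Let $\mathcal E_j(\eta)$ be the mean of $\mathcal E(h)$ at stage $j$.

### C. Absorption by the terminals

In this subsection $\ell=\ell_j$ and $R=R_j$. Let $\Lambda_r=\{|x|<r\ell\}$ for integer $r$. The next lemma, proved in App. D, says that a solution cannot hide from the terminals.

**Lemma 2.** *There is $C_2=C_2(\mu,B_1)$ such that the following holds with probability at least $1-CR^{-2}$. Every function $\psi$ on the plus sites that vanishes on the level-$j$ terminals in $\Lambda_{3R}$ satisfies*

$$\max_{\Lambda_R}|\psi|\le R^{C_2}\max_{\Lambda_{3R}}|(\lambda-A)\psi|.\tag{7}$$

Put $a=2C_2+8$, $b=40(a+1)$ and $\eta_j=R_{j+1}^{-b}$. While level $j$ is open, the background rate hardly matters.

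**Lemma 3.** *For $j_0\le j\le j_*$ and $\eta,\eta'\in[\eta_{j+1},\eta_{j-1}]$,*

$$|\mathcal E_j(\eta)-\mathcal E_j(\eta')|\le R_j^{-1}\mathcal D(h).$$

*Proof.* By symmetry we need only compare $c_{xy}$ for $|x|<\rho$. For a source $y$ put $\psi=\Gamma_y^{1/2}G|y\rangle$, so that $c_{yz}=\Gamma_z|\psi_z|^2$. Define $\tilde\psi$ on all plus sites by setting $\psi$ to zero on the open terminals and continuing it into each closed cavity as a solution of $(\lambda-A)\tilde\psi=0$. The equation for $\psi$ gives

$$|(\lambda-A)\tilde\psi|(z)\le C\sum_{|z'-z|\le1}\Gamma_{z'}^{1/2}|\psi_{z'}|+C\delta_{zy}.\tag{8}$$

*Bad cells form small clusters.* Divide the $(s,t)$ plane into square cells of side $R\ell$, centered at skeleton crossings. A cell is *good* if Eq. (7) holds around its center and the corresponding $\Lambda_{4R}$ meets no pocket of higher level. A tile of level $i$ is a pocket with probability at most $e^{-\kappa\ell_i}$. For large $K$, a cell is therefore bad with probability at most $1/R$.

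Pockets with $\ell_i>R$ occur within $20R^a$ of $x$ with probability at most $e^{-cR}$. Apart from these, goodness is a local event. By (P2), $k$ given cells that are ten cells apart are then all bad with probability at most $R^{-k}+e^{-cR}$. A bad cluster of diameter $20k$ cells, with diagonal contacts allowed, contains such a family. So for every $n$ there is a constant $D$ such that, except with probability $R^{-n}$, all bad clusters within $10R^a$ of $x$ have diameter less than $D$. Assume this event.

*The flux decays.* Let $|y-x|\le R^a$. Let $F_m$ be the sum of $\Gamma|\psi|^2$ over the cells more than $m$ cells away from $y$. Let $\Omega_m$ consist of the remaining cells together with the bad clusters that meet them.

By current conservation, $F_{m+D}$ is at most the sum of $|\psi_z\psi_{z'}|$ over the bonds leaving $\Omega_m$. Each such bond has an endpoint in a good cell, around which all level-$j$ terminals are open. Equations (7) and (8) give, for $m\ge6$,

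$$F_{m+D+5}\le R^{2C_2+3}\,(F_{m-5}-F_{m+D+5}).$$

Iterating $R^{2C_2+5}$ times yields

$$\sum_{|z-y|\ge R^a}c_{yz}\le e^{-R}.\tag{9}$$

*Distant pairs.* We have $\eta,\eta'\ge R^{-K^2b}$. Use Eq. (9) for $R^a\le|x-y|\le R^{2K^2b}$, with $n=10K^2b$, and Eq. (3) beyond. By Eq. (4), these pairs contribute at most $R^{-2}\mathcal D(h)$ to either energy.

*Nearby pairs.* Take a box $\Lambda$ of type $\Lambda_r$, centered at a skeleton crossing and lying between the balls of radii $3R^a$ and $4R^a$ around $x$. By Eq. (5), $\|(\lambda-A|_\Lambda)^{-1}\|\le R^{10a}$ except with probability $R^{-6a}$. The outer boundary of $\Lambda$ meets no closed cavity, so Eq. (9) controls $\tilde\psi$ there. Equations (2), (8) and (9) then give $\|\psi\|\le CR^{10a}$ for every source $y$ with $|y-x|\le R^a$, at both values of the background rate.

If $x$ or $y$ has only the background rate, it follows that $c_{xy}\le CR^{20a-b}$. Otherwise $|G_{xy}|\le1$, and the resolvent identity shows that $G_{xy}$ changes by at most $CR^{20a-b}$ between $\eta$ and $\eta'$. In both cases the mean change of $c_{xy}$ is at most $CR^{-6a}$. By Eq. (4), nearby pairs contribute at most $CR^{-2a}\mathcal D(h)$ to the difference. $\square$

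### D. Closing the terminals

**Lemma 4.** *For $j_0\le j\le j_*$ and $\eta\in[\eta_{j+1},\eta_{j-1}]$,*

$$\mathcal E_{j+1}(\eta)\le\mathcal E_j(\eta)+R_j^{-1}\mathcal D(h).$$

*Proof.* Condition on the stage-$j$ system. Close the active terminals of level $j$ with the independent Cauchy variables from (iii). By Lemma 1 the mean energy does not increase.

It remains to replace each $\xi$ by $g$. Put $\delta=e^{-B_2\ell_j}\le\eta^{20}$. Except with probability $C\eta^{-4}\delta$, we have $|g-\xi|\le\delta$ at all these ports within $2\eta^{-2}$ of a given site $x$. By Eq. (3), restricting either operator to that ball changes $G_{xy}$ by $O(e^{-c/\eta})$. The restricted Green functions differ by at most $\delta\eta^{-2}$.

Thus the mean change of $c_{xy}$ is at most $C\eta^{16}$ for $|x-y|\le\eta^{-2}$. Equations (3) and (4) bound the total error by $C\eta^8\mathcal D(h)$. $\square$

*Proof of the theorem.* For small $\eta$ choose $j_*$ with $\eta_{j_*+1}<\eta\le\eta_{j_*}$. Then $\eta\le\rho^{-40}$ and $\log\rho\ge c\log(1/\eta)$.

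Equations (3) and (4) give $\mathcal E_{j_0}(\eta_{j_0})\le C\mathcal D(h)$, with $C$ independent of $j_*$. Alternate Lemmas 4 and 3. Since $\sum_jR_j^{-1}<\infty$, we obtain

$$\mathcal E_{j_*+1}(\eta)\le C\mathcal D(h).$$

Let $\hat G$ be the Green function at this final stage, where every terminal is closed. Choose $h_x=\big(1-\log(1+|x|)/\log\rho\big)_+$. In two dimensions $\mathcal D(h)\le C/\log\rho$, so

$$\mathbb E\,\eta\sum_{|y|\ge\rho}|\hat G_{0y}|^2\le C/\log\rho.\tag{10}$$

We now return to the true resolvent $G=(\lambda+i\eta-A)^{-1}$. Its entries are Cauchy transforms of measures of total variation at most one. The weak-type maximal inequality [19] says that $\sup_\eta|G_{xy}|>M$ only on a set of $\lambda$ of measure at most $C/M$. Take $M=\rho^6$, sum over $x,y\in\mathcal B$, and argue as after Eq. (5). Except with probability $1/\rho$, all entries of $G$ in $\mathcal B$ are at most $\rho^6$.

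Adding the probe at the origin gives

$$G^0_{xy}=G_{xy}-\frac{iG_{x0}G_{0y}}{1+iG_{00}}.$$

Since $|1+iG_{00}|\ge1$, the restriction of $G^0$ to $\mathcal B$ has norm at most $C\rho^{14}$. By the Schur complement formula, $\hat G$ is obtained from $G^0$ by removing the rate $\eta$ from the active cavities, which lie in $\mathcal B$. A Neumann series shows that the two differ by at most $C\eta\rho^{28}$ on the host sites of $\mathcal B$. Using Eq. (2) for $\hat G$,

$$\frac{|\mathrm{Im}\,G_{00}|}{|1+iG_{00}|^2}=-\mathrm{Im}\,G^0_{00}-|G^0_{00}|^2\le\eta\sum_{|y|\ge\rho}|\hat G_{0y}|^2+C\eta\rho^{28}.$$

The left side never exceeds one, and $|1+iG_{00}|^2\le2(1+|G_{00}|^2)$. Taking expectations and using Eq. (10) proves Eq. (6). $\square$

## V. Conclusions & Outlook

The Ising transition creates an infinite cluster, but it creates no absolutely continuous spectrum at any positive temperature. The ergodic behavior observed in Ref. [6] therefore cannot persist, in the sense of the corollary, on a set of energies of positive measure. The same conclusion holds for uncorrelated site percolation.

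We have not proved that the spectrum is pure point. The theorem does not exclude singular continuous spectrum, diffusion, or $D_q=1$ with subpolynomial corrections. The constant in Eq. (6) is not explicit, so it gives no estimate of the crossover length relevant to simulations. Our cavities also need impenetrable walls, and a finite coupling between the particle and the spins would require a different construction.

## Appendix A: Links

The *value* of a finite rooted graph is the diagonal entry of $(\lambda-A)^{-1}$ at its root. Attaching the root to a site by one bond adds this value to the potential at that site.

A *link* is a finite connected set of sites in $x_2\le0$ whose leftmost and rightmost columns each contain one site, lying on the axis. These are its output and input sites. A potential $u$ at the input produces at the output the value

$$G_{\rm out,out}+\frac{G_{\rm out,in}^2\,u}{1-uG_{\rm in,in}},$$

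where $G$ is the resolvent of the link. For transcendental $\lambda$ this map belongs to $PSL_2(\mathbb R)$. Placing links end to end composes their maps. A single site gives $J(u)=1/(\lambda-u)$.

**Lemma 5.** *For almost every $\lambda\in(0,4)$, the link maps are dense in $PSL_2(\mathbb R)$.*

*Proof.* We first show that the values $g_n$ of $n\times n$ squares rooted at a corner are dense in $\mathbb R$. This is a value-distribution argument as in Ref. [20]. In the upper half-plane $g_n\to g_\infty$, the value of the quadrant. Its spectral measure is a convolution of two semicircle laws, so $g_\infty(\lambda+i0)$ is nonreal on $(-4,4)$.

Fix an interval $I$. The harmonic measure of $I$ seen from $g_n(z)$ is a bounded harmonic function of $z$ with boundary values $1_I(g_n(\lambda))$. These boundary values converge weakly to a function that is positive on $(-4,4)$. Hence the set of such $\lambda$ for which no $g_n$ lies in $I$ is null. Now let $I$ range over the rational intervals.

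Next we build long cables. Take a rectangle of width $d$ and length $n$, entered at its two top corners. Its modes satisfy $2\cos k_i=\lambda-2\cos\frac{\pi i}{d+1}$. For the least $d$ with $k_1$ real, all other $k_i$ are nonreal, because $2\pi/(d+1)\ge\pi/d$. With weights $\omega_i>0$ independent of $n$,

$$G_{\rm in,in}=G_{\rm out,out}=\sum_i\frac{\omega_i\sin nk_i}{\sin(n+1)k_i},\qquad G_{\rm out,in}=\sum_i\frac{\omega_i\sin k_i}{\sin(n+1)k_i}.$$

Let $n\to\infty$ along a subsequence on which $\sin(n+1)k_1$ has a nonzero limit and $\sin nk_1$ converges. The cable maps then converge to some $T\in PSL_2(\mathbb R)$.

Form a link from three single sites, a cable and one more site. From the second site hang a stem of $d$ sites, ending at the corner of a square that lies beneath the cable. The cable can be as long as needed. So the closure of the link maps contains $K_1\tau_yK_2$ for every translation $\tau_y$, where $K_1=J^2$ and $K_2=JTJ$.

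Since $J$ does not fix $K_1(\infty)$, one of $K_2K_1$ and $K_2JK_1$ does not fix $\infty$. Call it $K_3$. The lower-left entry of $K_3\tau_yK_3$ is a nonconstant affine function of $y$. A matrix in $SL_2(\mathbb R)$ is determined by a nonzero lower-left entry up to translations on both sides. Hence the products $K_1\tau_{y_1}K_3\tau_{y_2}K_3\tau_{y_3}K_2$ are dense. $\square$

## Appendix B: Chains of random clusters

Fix $\lambda_0$ as in Lemma 5. An *ornament* is a rooted cluster whose root is the only site in its lowest row. It can be attached above the input site of a link, where its value is added to $u$.

A *recipe of size $n$* prescribes at most $n$ spins, including the outer boundaries of some disjoint boxes. It fills these boxes independently, each according to the marginal of $\mu$ conditioned on an event of probability at least $e^{-\text{perimeter}}$. All other spins follow their conditional Gibbs law. By (P1), a recipe of size $n$ inside a tile, or a mixture of such recipes, has law at most $e^{Cn}\mu_Q$, with $C=C(\mu)$.

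**Lemma 6.** *For every $B$ and all large $N$, there is a random ornament of half-width at most $N$, made by a recipe of size at most $10N$, whose value $Y$ has two properties. First, $|Y(\lambda_0)|\le5$. Second, the list of its first $2N+5$ Laurent coefficients at infinity, called its type, takes each value with probability at most $e^{-BN}$.*

*Proof.* Explore the half-plane cluster of the origin by graph distance. At step $r$, reveal the $k_r$ unexamined neighbors of the sites at distance $r-1$. The exploration stops at this step with conditional probability at least $\kappa^{k_r}$, so $k_r\to\infty$ almost surely on survival. By (P3) there is $c_0>0$ such that, for every $k$, some $r_0$ satisfies

$$\mathbb P(k_r\ge k\text{ for all }r\ge r_0)\ge c_0.$$

The number $m_{2r}$ of closed walks of length $2r$ from the origin is a function of the earlier steps plus $\sum_yn_y^21_{\{\sigma_y=+\}}$. Here $y$ runs over the $k_r$ new sites, and $n_y\ge1$ is the number of shortest paths to $y$, which is already known.

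The new sites lie on one sublattice, so they are independent given all other spins. By the Kolmogorov–Rogozin inequality [21], $m_{2r}$ takes any given value with conditional probability at most $C/\sqrt{k_r}$. Condition on $k_r\ge k$ for $r_0\le r\le N$. Then each list $(m_2,\dots,m_{2N})$ has probability at most $c_0^{-1}(C/\sqrt k)^{N-r_0}$.

All this depends only on the box $[-N,N]\times[0,N]$. Let $g$ be the value of the cluster of the origin in this box. Its Laurent coefficients are the numbers $m_i$. Add a stem of one or two sites, giving $J(g)$ or $J^2(g)$, and close the rest of the boundary with minus spins.

At $\lambda_0$, one of these two values has modulus at most $5$. Fix a stem for which this has probability at least $1/2$, and condition on that event too. The type determines $m_2,\dots,m_{2N}$, so it suffices to take $k$ and then $N$ large. $\square$

We use the following result of Gan, Guo and Wang (Ref. [11], Theorem 2.1 with $m=1$).

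**Projection theorem.** *Let $0<\alpha<1$ and $\tau>0$. For each $\theta$ in a $\delta$-net of $[-1,1]$, tile $\mathbb R^n$ by $\delta\times1\times\dots\times1$ boxes whose short side is parallel to $e(\theta)=(1,\theta,\dots,\theta^{n-1}/(n-1)!)$. Let $\pi$ be a finite measure on the unit ball that gives every ball of radius $r$ mass at most $Sr^\alpha$. If a family $\mathcal W$ of these boxes covers each point of $\operatorname{supp}\pi$ at least $c\delta^{\tau-1}$ times, then*

$$|\mathcal W|\ge c'\,\pi(\mathbb R^n)\,S^{-1}\delta^{-1-\alpha+C_n\sqrt\tau},$$

*where $c'>0$ does not depend on $\delta$ or $\pi$.*

By Lemma 5, choose a link $M$ whose map at $\lambda_0$ is close to $1/(20-u)$. For complex $\lambda$ near $\lambda_0$, it maps both $\{|u|\le7\}$ and $\infty$ into $\{|u|<1/2\}$. It also satisfies $|M(u)-M(u')|\ge10^{-3}|u-u'|$ for $|u|,|u'|\le7$.

**Lemma 7.** *For every $\varepsilon>0$ there are an open interval $U\ni\lambda_0$ and an integer $k$ with the following property. For $\delta=e^{-i}$ and all large integers $i$, there is a random ornament made by a recipe of size at most $\varepsilon\log(1/\delta)$. Its width is bounded independently of $\delta$, and its value satisfies $|X|\le1/2$ on $U$. For almost every $\lambda\in U$ and all small $\delta$:*

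*(a) $\mathbb P(X\in I)\le\delta^{1/4}$ for every interval $I$ of length $\delta^k$;*

*(b) the law of $X$ dominates a measure of mass $1/2$ that gives each interval of length $\delta$ mass at most $\delta^{1-\varepsilon}$.*

*Proof.* Take $B\ge30$ and $N$ as in Lemma 6. Put $F=M^{3N}$ and $m=\lceil\log(1/\delta)/(BN)\rceil$. Join $m$ copies of the link $F$, and attach an independent ornament from Lemma 6 at each input. The value is

$$X=F\big(Y_1+F(Y_2+\dots+F(Y_m)\dots)\big).$$

Rotated by a right angle, this chain is itself an ornament. Its size is at most $C(\lambda_0)Nm$, which is at most $\varepsilon\log(1/\delta)$ for large $B$.

Each $Y_j$ ranges over finitely many rational functions. So $|Y_j|\le6$ on a complex disc around $\lambda_0$, and on this disc $X$ is analytic with $|X|\le1/2$.

For each position $j$ and each type, draw one representative from the conditional law given that type. Drawing the types afterwards reproduces the original law. We condition on the representatives, so that $X$ depends only on the sequence of types. All constants below are uniform in the representatives.

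*Separation.* We use a compactness argument like that of Ref. [22]. Suppose two type sequences first differ at position $j$, and let $\Delta$ be the difference between their arguments of the $j$th copy of $F$. Then $|X-X'|\ge e^{-21Nj}|\Delta|$.

The two tails after position $j$ are either empty or agree within distance $3N-1$ of their roots. So their first $2N+5$ Laurent coefficients agree. One of the first $2N+5$ coefficients of $\Delta$ is therefore a nonzero integer.

All these functions $\Delta$ are locally uniformly bounded on the union of the disc and $\mathbb C\setminus[-4,4]$, which is connected. They form a normal family whose closure omits zero. By Hurwitz's theorem there are a smaller disc and constants $k,c$ such that, on that disc,

$$|X-X'|\ge c\,e^{-21Nj}\,\mathrm{dist}(\lambda,Z)^k,\tag{11}$$

where the set $Z$ depends on the pair and has at most $k$ points. Take $U$ compactly inside this disc.

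*Proof of (a).* Two independent type sequences first differ at $j$ with probability at most $e^{-BN(j-1)}$. They coincide with probability at most $\delta$. By Eq. (11),

$$\int_U\mathbb P(|X-X'|\le\delta^k)\,d\lambda\le C\delta .$$

Average over the representatives. By Borel–Cantelli, the integrand is eventually at most $\delta^{1/2}$ for almost every $\lambda$. Cauchy–Schwarz gives (a).

*Proof of (b).* Put $\epsilon=\varepsilon/4$, choose an integer $n\ge k/\epsilon$, and let $\zeta=\delta^{1/n}$. On an interval $[\lambda_1-\zeta,\lambda_1+\zeta]$ meeting $U$, Taylor's theorem gives

$$X(\lambda_1+\zeta\theta)=\mathbf a\cdot e(\theta)+O(\delta),\qquad|\mathbf a|\le\tfrac34 .$$

Suppose two sequences have vectors $\mathbf a$ in the same ball of radius $r\ge\delta$. By Eq. (11), their first difference $j$, if there is one, satisfies $e^{-21Nj}\le Cr\zeta^{-k}$. The sequences in that ball thus share all earlier types, and the ball has probability at most $Cr\zeta^{-k}\le C\delta^{-\epsilon}r$. After smearing $\mathbf a$ uniformly over a ball of radius $\delta$, this holds for all $r>0$.

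Call an interval of the $\delta$-grid *heavy* at $\lambda$ if $X(\lambda)$ lies in it with probability greater than $\delta^{1-3\epsilon}$. There are at most $\delta^{-1+3\epsilon}$ heavy intervals. Let $q(\lambda)$ be their total probability, and suppose that its mean over $[\lambda_1-\zeta,\lambda_1+\zeta]$ exceeds $\delta^\tau$.

Near each net point $\theta$, choose a parameter within $2\delta$ at which $q$ is maximal. Include in $\mathcal W$ the boxes for $\theta$ that meet the unit ball and on which $\mathbf a\cdot e(\theta)$ comes within $C\delta$ of an interval heavy at that parameter. Then $|\mathcal W|\le C\delta^{-2+3\epsilon}$.

The number of boxes containing $\mathbf a$ has mean at least $c\delta^{\tau-1}$ and never exceeds $C\delta^{-1}$. So a compact set of probability at least $c\delta^\tau$ is covered at least $c\delta^{\tau-1}$ times. The projection theorem with $\alpha=1-\epsilon$ gives

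$$|\mathcal W|\ge c\,\delta^{-2+2\epsilon+\tau+C_n\sqrt\tau}.$$

For small fixed $\tau$ and small $\delta$, the two bounds contradict each other.

Hence $\int_Uq\,d\lambda\le C\delta^\tau$. By Borel–Cantelli, the average of $q$ over the representatives is eventually at most $1/2$ for almost every $\lambda$. Discarding the heavy intervals and averaging proves (b). $\square$

## Appendix C: Proof of the proposition

We may take $B_0$ to be an integer. Apply Lemma 7 with $\delta_0=e^{-4B_0\ell}$ and $\varepsilon_0=1/(400B_0)$. This gives an ornament $X_0$ of size at most $\ell/100$, and an exponent $k_0$ that does not depend on $B_2$.

Next put $\delta=e^{-B_3\ell}$, where the integer $B_3$ is large compared with $B_2$. Apply Lemma 7 again, with $\varepsilon$ small compared with $1/B_3$, to get independent ornaments $X_1,\dots,X_4$. Let $F$ now be a power of $M$ long enough to keep neighboring ornaments apart. It is not affine, since $F(\infty)$ is finite. Form

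$$u_0=X_0,\qquad u_i=X_i+F(u_{i-1}),\quad1\le i\le4 .$$

*Smoothing.* Restrict $X_1,\dots,X_4$ to the measures of Lemma 7(b). Temporarily add independent uniform noise from $[-\delta,\delta]$ to each. Their densities then have $L^2$ norm at most $C\delta^{-\varepsilon/2}$, and so does the density of $F(u_1)$.

The Fourier transform of the law of $u_2$ therefore has $L^1$ norm at most $C\delta^{-\varepsilon}$. Since $F''\neq0$ on $[-7,7]$, Fourier inversion and van der Corput's second-derivative bound show that the transform of the law of $F(u_2)$ is at most $C\delta^{-\varepsilon}(1+|\omega|)^{-1/2}$ at frequency $\omega$.

It follows that the density of $u_3$ has Sobolev $H^{1/2}$ norm at most $C\delta^{-3\varepsilon/2}$. The smooth change of variables $F$ preserves this bound, by interpolation between $L^2$ and $H^1$. Cauchy–Schwarz now shows that the density $f$ of $u_4$ satisfies

$$\int(1+|\omega|)^{1/2}|\hat f(\omega)|\,d\omega\le C\delta^{-2\varepsilon}.$$

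So $f$ has $\tfrac12$-Hölder norm at most $C\delta^{-2\varepsilon}$. It has mass $1/16$ and is supported in $[-3,3]$. Hence $F(u_4)$ has density at least $c$ on some interval of length $c\delta^{4\varepsilon}$.

*Spreading.* By Lemma 5, choose three links with maps close to $u/2-0.6$, $u/2$ and $u/2+0.6$. After shrinking $U$, they map $[-2,2]$ into itself with derivative at most $2/3$, and their images of $[-1,1]$ cover $[-1,1]$.

Let $Y$ be the value of a uniformly random word of length $\lceil13\varepsilon\log(1/\delta)\rceil$ in these links. It lies within $\delta^{5\varepsilon}$ of any given point of $[-1,1]$ with probability at least $\delta^{15\varepsilon}$. Attach the rotated word as one more ornament. Then $Y+F(u_4)$ has density at least $c\delta^{15\varepsilon}$ on an interval of length $2$ inside $[-2,2]$.

Finally apply a link chosen uniformly from a fixed finite list. We take the maps in this list close to a fine net of rotations of the projective line, so that they carry any such interval onto overlapping arcs covering the line. Removing the noise moves the result by $O(\delta)$. In the variable $\arctan u$, every arc $I$ with $|I|\ge\delta^{1/2}$ now has probability at least $c\delta^{15\varepsilon}|I|$.

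*Placement.* For small $\varepsilon$ and large $\ell$, the whole structure has size and diameter at most $\ell/10$, and $c\delta^{15\varepsilon}\ge e^{-\ell}$. Put it at the center of the tile. Join its root to $v$ by a path of length $O(\ell)$ with no other contacts, and prescribe the wall. This is a mixture of recipes of size $O(\ell)$ that does not depend on $\lambda\in U$, which proves (i).

The path acts by a power of $J$, which distorts arc lengths by at most $e^{C\ell}$, with $C$ absolute. Given everything except $X_0$, the map $X_0\mapsto\arctan g$ therefore has derivative at least $e^{-C\ell}$ for large $\ell$. Lemma 7(a) gives (ii), with $B_1=4B_0k_0+C$.

Likewise, every arc with $|I|\ge e^{C\ell}\delta^{1/2}$ contains $\arctan g$ with probability at least $e^{-C\ell}|I|$. Divide the projective line into $\lceil e^{4B_2\ell}\rceil$ equal arcs, which meet this length condition for large $B_3$. Let $\nu_v^*$ be the equal-weight mixture of $\nu_v$ conditioned on each arc. Then $\nu_v^*\le e^{C\ell}\nu_v$.

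A standard Cauchy variable has uniform arctangent, so it can be coupled to lie in the same arc as $g$. If $|\xi|\le e^{B_2\ell}$, then $|g-\xi|\le e^{-B_2\ell}$ for large $\ell$. This proves (iii), with $C_1$ depending only on $\mu$. $\square$

## Appendix D: Proof of Lemma 2

Write $w=w_j$. It suffices to treat real $\psi$ with $|(\lambda-A)\psi|\le1$ on $\Lambda_{3R}$. We call a quantity *bounded* if it is at most $R^C$, with $C$ depending only on $\mu$ and $B_1$. The *residual* of a function is its image under $\lambda-A$.

*Three comparison configurations.* Given the skeleton, we can generate $\sigma$ and its terminals as follows.

1. Fill every tile from $(\mu_Q-w\bar\nu)/(1-w)$. Call the result $\sigma^\circ$.
2. Declare each tile *selected*, independently, with probability $w$. Filling the selected tiles with minus spins gives $\sigma^e$.
3. Give each selected tile an independent uniform port $v$, and fill it from $(\nu_v-w\nu_v^*)/(1-w)\le2\nu_v$. Call the result $\sigma'$.
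4. Make each selected tile a terminal with probability $w$, and refill the terminals from $\nu_v^*$. This gives $\sigma$.

*Resolvent bounds.* The laws of $\sigma^\circ$, $\sigma^e$ and $\nu_v$ do not depend on $\lambda$. By Eq. (5), except with probability $CR^{-2}$, the following resolvents have norm at most $R^8$:

- those of $\sigma^\circ$ and $\sigma^e$ on every $\Lambda_r$ with $r\le3R$;
- those of $\sigma^\circ$ on each tile in $\Lambda_{3R}$;
- those of $\sigma'$ on each selected cavity there.

The law of $\sigma'$ does depend on $\lambda$, so for it we use Stollmann's argument [23]. Its Schur complement on the ports in $\Lambda_r$ is $S-\mathrm{diag}(g_v)$, with $S$ determined by $\sigma^e$ and the ports.

Shift the $g_v$ one at a time across a window of length $e^{-B_1\ell}$. At each step the number of nonpositive eigenvalues changes only if $g_v$ lies in an interval of that length, determined by the other variables. By (ii), an eigenvalue lies within $e^{-B_1\ell}/2$ of zero with probability at most $CR^2e^{-B_0\ell}$. For large $B_0$, the resolvents of $\sigma'$ on all these $\Lambda_r$ are therefore bounded too, except with probability $CR^{-2}$.

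*A sampling principle.* Fix one of the three configurations, a box $\Lambda_r$, and a set $Z$ of at most $d$ sites, with $d\ge1$. A function whose residual is bounded off $Z$ is a bounded function plus an element of a fixed space of dimension at most $d$. This space is spanned by the resolvent columns at $Z$.

Consider linear functionals indexed by sites outside $Z$, each a sum of at most four values of the function. Suppose that a random sample of them misses any given $m$ with probability at most $e^{-wm/2\ell}$. We claim that, whenever the sampled functionals are bounded, all but $dw^{-2}$ of the functionals are bounded.

This is a sample-compression argument [24]. Restrict the sampled functionals to the fixed space, and choose among them a basis of their span with maximal volume. By Cramer's rule, each sampled functional is a combination of this basis with coefficients in $[-1,1]$. The functionals that are not such combinations form a set that is determined by the basis and is missed by the sample.

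There are at most $R^{8d}$ choices of $Z$ and of the basis. The claim therefore holds simultaneously for all $Z$, except with probability $R^{8d}e^{-d/(2\ell w)}$. This is less than $R^{-2}$ even after summing over $r$ and $d$.

*One round.* Let $\phi=\psi1_{\Lambda_r}$, and suppose that its residual in $\Lambda_r$ is bounded off a set $Z$ of at most $d$ sites. We show that $\psi$ is bounded on $\Lambda_r$ outside $dw^{-10}$ sites. Note that $C\ell^2\le1/w$.

First, $\phi$ vanishes on the terminals, so it has the same residual for $\sigma'$. Apply the principle to its values at the ports of the selected tiles, with the terminals as the sample. These values are bounded with at most $d+dw^{-2}$ exceptions. If a selected tile has a bounded port value and avoids $Z$, the cavity resolvent bounds $\phi$ on the whole tile.

Let $\phi_1$ be $\phi$ set to zero on all selected tiles. Then $\phi-\phi_1$ and the $\sigma'$-residual of $\phi_1$ are bounded off a set $Z_1$ of at most $dw^{-3}$ sites.

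Second, for a wall site $x$ let $u(x)$ be the sum of $\phi_1$ over its skeleton neighbors. At a port, $-u$ is the $\sigma'$-residual of $\phi_1$, so it is bounded off $Z_1$. Apply the principle to $\sigma^e$, with the functionals $u(x)$ on the walls of the selected tiles and the uniform ports as the sample. Then $u$ is bounded on all these walls off a set $Z_2\supset Z_1$ of at most $dw^{-6}$ sites.

Third, regard $\phi_1$ as a function on $\sigma^\circ$. Inside a selected tile its residual is $-u$ on the wall and zero in the cavity. So its residual is bounded off $Z_2$. Apply the principle to $\sigma^\circ$, with the functionals $u(x)$ on all walls and the ports of the selected tiles as the sample. Then $u$ is bounded with at most $dw^{-8}$ further exceptions.

On each tile containing no exceptional site, the tile resolvent now bounds $\phi_1$. Since $\lambda\ne0$, the equation then bounds $\phi_1$ at each skeleton site outside $Z_2$ that touches only such tiles. This completes the round.

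*Two rounds suffice.* For $r=3R$, take $Z$ to be the sites next to the boundary, so $d\le24R\ell$. After one round, some layer $|x|=r\ell$ with $2R\le r<3R$ contains at most $dw^{-10}/R$ exceptional sites. For this $r$, the hypothesis of the round holds with $d=96\ell w^{-10}$.

After a second round, some layer with $R\le r<2R$ contains at most $96\ell w^{-20}/R<1$ exceptional sites, hence none. The residual of $\psi1_{\Lambda_r}$ is then bounded on all of $\Lambda_r$. The resolvent bound for $\sigma'$ gives Eq. (7). $\square$

## References

[1] P. W. Anderson, Phys. Rev. **109**, 1492 (1958).

[2] E. Abrahams, P. W. Anderson, D. C. Licciardello and T. V. Ramakrishnan, Phys. Rev. Lett. **42**, 673 (1979).

[3] S. Kirkpatrick and T. P. Eggarter, Phys. Rev. B **6**, 3598 (1972).

[4] C. M. Soukoulis and G. S. Grest, Phys. Rev. B **44**, 4685 (1991).

[5] B. S. Dillon and H. Nakanishi, Eur. Phys. J. B **87**, 286 (2014); see also arXiv:2510.22148.

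[6] G. De Tomasi, O. Hart, C. Glittum and C. Castelnovo, *Effects of critical correlations on quantum percolation in two dimensions*, arXiv:2203.14977.

[7] J. Ding and C. K. Smart, Invent. Math. **219**, 467 (2020); L. Li, S. Liu and L. Zhang, arXiv:2609.30209.

[8] L. Li, Commun. Math. Phys. **393**, 151 (2022).

[9] C. Bordenave, Ann. Henri Poincaré **16**, 2465 (2015); S. Becker and I. Oltman, arXiv:2609.38017.

[10] OpenAI, *Pure-point spectrum for the two-dimensional Anderson model at every positive disorder*, preprint (2026), github.com/openai/math.

[11] S. Gan, S. Guo and H. Wang, *A restricted projection problem for fractal sets in $\mathbb R^n$*, Camb. J. Math. **12** (2024), arXiv:2211.09508.

[12] A. Coniglio, C. R. Nappi, F. Peruggi and L. Russo, Commun. Math. Phys. **51**, 315 (1976).

[13] H. Kesten, *Percolation Theory for Mathematicians* (Birkhäuser, 1982).

[14] B. M. McCoy and T. T. Wu, *The Two-Dimensional Ising Model* (Harvard, 1973).

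[15] C. M. Newman, Commun. Math. Phys. **74**, 119 (1980).

[16] J. T. Chayes, L. Chayes and R. H. Schonmann, J. Stat. Phys. **49**, 433 (1987).

[17] M. Aizenman and S. Warzel, *Random Operators* (AMS, 2015).

[18] M. Büttiker, Phys. Rev. B **33**, 3020 (1986); P. Lloyd, J. Phys. C **2**, 1717 (1969).

[19] E. M. Stein, *Singular Integrals and Differentiability Properties of Functions* (Princeton, 1970).

[20] S. V. Breimesser and D. B. Pearson, Math. Phys. Anal. Geom. **3**, 385 (2000).

[21] B. A. Rogozin, Theory Probab. Appl. **6**, 94 (1961).

[22] M. Hochman, Ann. of Math. **180**, 773 (2014). For the relation between bounded tangency order and projection estimates, see also J. Zahl, arXiv:2307.05894.

[23] P. Stollmann, Arch. Math. **75**, 307 (2000).

[24] N. Littlestone and M. Warmuth, *Relating data compression and learnability*, technical report (1986).
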